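\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sm}{\setminus}

\title{An Asymptotically Tight Bound for the List Version of Hadwiger's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2007, Kawarabayashi and Mohar conjectured that graphs with no $K_t$ minor are $O(t)$-list-colorable. In 2020, Postle proved the bound $O(t(\log\log t)^6)$. The conjecture was recently proved by OpenAI, and Postle and Wood showed that lists of size $219t$ suffice. On the other hand, Steiner constructed graphs with no $K_t$ minor that need lists of size $(2-o(1))t$. We close this gap by proving that every graph with no $K_t$ minor is $(2+o(1))t$-list-colorable. The main new ingredient is a version of the Reed--Seymour theorem on fractional coloring in which the branch sets touch twice.
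\end{abstract}

\section{Introduction}

Graphs are finite and simple. We write $h(G)$ for the largest $t$ such that $G$ has a $K_t$ minor.

Hadwiger conjectured in 1943 that $\chi(G)\le h(G)$. Put $t=h(G)$. Kostochka~\cite{Kos} and Thomason~\cite{Tho} proved that $\chi(G)=O(t\sqrt{\log t})$. Norin, Postle and Song~\cite{NPS} first improved this order of magnitude, and Delcourt and Postle~\cite{DP} reached $O(t\log\log t)$. In 2026, Norin and Steiner~\cite{NS} proved a linear bound and OpenAI~\cite{OAIa} disproved the conjecture itself. Norin~\cite{Nor} then showed that $\chi(G)\le 3t-2$; see also Wood~\cite{Woo}. For the fractional chromatic number, Reed and Seymour~\cite{RS} had proved the bound $2t$ in 1998.

\subsection{List Hadwiger's}

Kawarabayashi and Mohar~\cite{KM} conjectured that the list chromatic number $\chi_\ell(G)$ is also $O(t)$. Postle~\cite{Pos} proved the bound $O(t(\log\log t)^6)$. The conjecture was proved by OpenAI~\cite{OAIb}, and Gu and Xu~\cite{GXa} gave a shorter proof. Postle and Wood~\cite{PW} showed that $\chi_\ell(G)\le 219t$ and asked for the best constant. Improving on Bar\'at, Joret and Wood~\cite{BJW}, Steiner proved the following lower bound.

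\begin{thm}[\cite{Ste}]\label{t:lower}
For every $\eps>0$ and all large $t$, some graph with no $K_t$ minor has list chromatic number at least $(2-\eps)t$.
\end{thm}

Steiner asked whether this is optimal up to the lower-order term. We show that it is.

\begin{thm}\label{t:main}
For every $\eps>0$ and all large $t$, every graph with no $K_t$ minor is $(2+\eps)t$-list-colorable.
\end{thm}

Thus the maximum list chromatic number of a graph with no $K_t$ minor is $(2+o(1))t$. In particular, the Reed--Seymour bound holds asymptotically for list coloring, and hence for ordinary coloring. We do not settle Steiner's finer question of whether exactly $2t$ colors suffice.

\subsubsection*{Notation}

Throughout, $\eps>0$ is small and fixed, and $t\to\infty$. The constants in $O(\eps)$ are absolute, so it is always enough to prove a statement with $O(\eps)$ in place of $\eps$. A quantity is \emph{polylogarithmic} if it is at most $(\log t)^C$, and \emph{tiny} if it is at most $(\log\log t)^C$. Here $C$ may depend on $\eps$ and on the corresponding exponents in the hypotheses. We omit inessential rounding.

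We identify a vertex set with the subgraph it induces. Weights are nonnegative, and $\alpha_w(X)$ is the maximum weight of an independent subset of $X$. A \emph{$\gamma$-random} subset contains each element independently with probability $\gamma$. A \emph{clique model} is a family of disjoint, connected, pairwise adjacent sets.

\section{Outline of Proof}

\subsection{Main Technical Theorems}

\begin{definition}
A \emph{rooted graph} is a pair $(G,S)$, where $h(G)\le t$ and $S$ is a clique. It is \emph{small} if $|V(G)|/t$ is polylogarithmic. We write $d_S(v)=|N(v)\cap S|\le t$. A set $X'\subseteq V(G)\sm S$ is \emph{$\gamma$-colorable} if it is $L$-colorable whenever
$$|L(v)|\ge\gamma\big((2+\eps)t-d_S(v)\big)\quad\text{for all }v\in X'.$$
\end{definition}

Subsets of $\gamma$-colorable sets are $\gamma$-colorable. In the next two theorems, $\gamma\le1$ and $1/\gamma$ is polylogarithmic.

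\begin{thm}\label{t:small}
If $(G,S)$ is a small rooted graph, then a $\gamma$-random subset of $V(G)\sm S$ is $\gamma$-colorable with probability at least $1-\exp(-t^{1/2})$.
\end{thm}

\begin{thm}\label{t:medium}
If $(G,S)$ is a rooted graph and $\log|V(G)|$ is polylogarithmic, then a $\gamma$-random subset of $V(G)\sm S$ is $\gamma$-colorable with probability at least $1-\exp(-t^{1/3})$.
\end{thm}

\subsection{Outline of Paper}

To round a fractional coloring to a list coloring, we need its independent sets to be well spread. We get this by finding them in a sparse random subset $R$. A complete minor in $R$ must therefore yield a proportionally larger one in $G$. This is false in general: if $G$ is complete multipartite with parts of large constant size, then $R$ is almost a clique, while $h(G)$ is close to $|V(G)|/2$. In Section~\ref{s:lift} we show that it is true when the branch sets touch twice in a suitable sense.

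Section~\ref{s:RS} is the core of the paper. There we show that touching twice costs nothing in the Reed--Seymour bound, for graphs of tiny independence number. Section~\ref{s:general} removes this restriction. Sections~\ref{s:small}, \ref{s:medium} and~\ref{s:large} prove Theorems~\ref{t:small}, \ref{t:medium} and~\ref{t:main}, respectively.

Several ideas are borrowed. Eggs and the parity argument in Section~\ref{s:RS} are due to Reed and Seymour~\cite{RS}. Fractional colorings were rounded in this setting by Norin and Steiner~\cite{NS}, and minors in several random subsets were combined by OpenAI~\cite{OAIb}. We use the fingerprint method of Kleitman and Winston and the R\"odl nibble. The joining and random attachment in Lemma~\ref{l:order}, and the raising of levels in Lemma~\ref{l:levels}, adapt arguments of Gu and Xu~\cite{GXb}.

\section{Previous Results}

We use the inequalities of Chernoff and McDiarmid, the Local Lemma and the minimax theorem freely. Below, $C$ is an absolute constant, and the \emph{density} of $G$ is $|E(G)|/|V(G)|$.

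\subsection{Density Results}

\begin{thm}[\cite{Kos,Tho}]\label{t:KT}
If $h(G)\le t$, then $G$ is $O(t\sqrt{\log t})$-degenerate.
\end{thm}

\begin{thm}[\cite{NPS}]\label{t:inc}
Let $G$ have density $d\ge C$ and let $s\ge1$. Then $G$ has a minor of density at least $sd$, or a subgraph with at most $Cs^3d$ vertices and density at least $d/(Cs)$.
\end{thm}

\begin{thm}[\cite{Mad}]\label{t:Mader}
Every graph of density $d$ has a $(d/2)$-connected subgraph.
\end{thm}

\begin{thm}[\cite{DM}]\label{t:DM}
Every connected graph $G$ has a connected dominating set of size less than $2\alpha(G)$.
\end{thm}

\subsection{Separators and Flows}

The first result is the separator theorem, applied recursively.

\begin{thm}[\cite{AST}]\label{t:AST}
For every $\delta>0$, one can delete at most $\delta|V(G)|$ vertices from $G$ so that every component has at most $Ch(G)^3/\delta^2$ vertices.
\end{thm}

\begin{thm}[\cite{CF}]\label{t:pad}
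If $h(G)\le t$, there is a random partition of $V(G)$ such that vertices in the same part have distance at most $C\eps^{-1}\log t$ in $G$, and each $N[v]$ lies in one part with probability at least $1-\eps$.
\end{thm}

The last is the theorem on directed product multicommodity flows, with vertex capacities.

\begin{thm}[\cite{LR}]\label{t:LR}
Let $T$ be an independent set of at least two terminals in a graph. Suppose that, for every partition $(T_1,T_2)$ of $T$, at least $\phi|T_1||T_2|$ non-terminals are needed to separate $T_1$ from $T_2$. Then $\phi/(C\log|T|)$ units of flow can be sent simultaneously between every two terminals, with each non-terminal carrying at most one unit.
\end{thm}

\section{Finding a Minor via a Random Subset}\label{s:lift}

In Sections~\ref{s:lift}--\ref{s:general}, $(G,S)$ is a small rooted graph, and
$$p=1/\lceil t^{0.01}\rceil,\qquad \tau=pt,\qquad m=\lceil(1+\eps)\tau\rceil.$$

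\begin{definition}
A \emph{marked model} is a sequence $B_1,\dots,B_m$ of disjoint connected sets, each of size at most $(\log t)^{1/4}$. The sets meeting $S$ are \emph{rooted} and come first. In each unrooted set, some pairs of vertices are \emph{marked}. The vertices of marked pairs carry labels from a fixed set of size $\exp((\log t)^{1/4})$. We require the following whenever $i<j$ and $B_j$ is unrooted:
\begin{quote}
$B_j$ has a marked pair $\{u,v\}$ such that $B_i$ is adjacent to every marked vertex of $B_j\cup\dots\cup B_m$ that has the label of $u$ or of $v$.
\end{quote}
A \emph{test} is any graph on $V(G)$ of maximum degree at most $t^{0.3}$. It \emph{spoils} $B_j$ if a marked pair of $B_j$ is one of its edges. A set $R$ is \emph{rich} if there is a random marked model in $R$ such that each fixed test spoils more than $t^{0.95}$ sets with probability at most $\exp(-t^{0.95})$.
\end{definition}

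A marked model is a clique model. The condition on tests holds if the model is built in at most $t$ random steps, each of which creates at most one spoiled set and does so with conditional probability at most $2t^{-0.1}$.

\begin{lem}\label{l:lift}
A $p$-random subset of $V(G)$ is rich with probability less than $1/t$.
\end{lem}
\begin{proof}
We first give each marked model a short description. Start with $D_\lambda=V(G)$ for each label $\lambda$, and do the following for $j=1,\dots,m$. Suppose that some $B_i$ with $i<j$ is adjacent to all marked vertices of label $\lambda$ in $B_j\cup\dots\cup B_m$, and that $|D_\lambda\sm N(B_i)|>t^{0.1}$. Then record $(\lambda,B_i)$ and replace $D_\lambda$ by $D_\lambda\cap N(B_i)$. Repeat this while possible. Let $\theta(j)$ be the number of records so far, and let $D_\lambda(\theta)$ be the value of $D_\lambda$ after $\theta$ records. There are at most $t^{0.9+o(1)}$ records. A marked vertex of $B_j$ with label $\lambda$ lies in $D_\lambda(\theta(j))$.

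The \emph{class} of an unrooted $B_j$ is $(\theta(j),\Pi)$, where $\Pi$ is the set of label pairs of its marked pairs. There are at most $t^{0.9+o(1)}$ possible classes. A set $B$ \emph{catches} $(\theta,\Pi)$ if both labels $\lambda$ of some pair in $\Pi$ satisfy $|D_\lambda(\theta)\sm N(B)|\le t^{0.1}$. Each $B_i$ catches the class of every later unrooted set. Order the classes that occur by their last occurrence. Then a rooted set catches all of them. An unrooted set that is not the last of its class catches its own class and all later ones.

The \emph{description} consists of the sequence of records and the ordered list of classes. There are at most $\exp(t^{0.9+o(1)})$ descriptions.

Suppose the lemma is false, and fix a suitable random model in each rich set. By averaging, there are a description $\mathcal D$ and a family $\mathcal R$ of rich sets such that $\mathcal R$ has probability at least $\exp(-t^{0.91})$, and the model in each member of $\mathcal R$ has description $\mathcal D$ with probability at least $\exp(-t^{0.91})$. By McDiarmid's inequality, a $p$-random set is within Hamming distance $t^{0.96}$ of $\mathcal R$ with probability $1-o(p)$. Hence $V(G)$ has a partition $R_1,\dots,R_{1/p}$ in which each $R_a$ is this close to some $R_a^*\in\mathcal R$.

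Independently for each $a$, draw the model in $R_a^*$ conditioned on having description $\mathcal D$. For each of its sets $B$, let $M(B)$ be the union of those sets $D_\lambda(\theta)\sm N(B)$ that have size at most $t^{0.1}$. Since $D_\lambda(\theta)$ decreases with $\theta$, we have $|M(B)|\le t^{0.1+o(1)}$.

Let $F_a$ consist of the pairs contained in some $M(B)$, where $B$ belongs to a model other than the $a$th. At most $t^{0.9+o(1)}$ vertices have degree greater than $t^{0.3}$ in $F_a$. Deleting the edges at these vertices leaves a test that is independent of the $a$th model. Despite the conditioning, we may therefore assume for every $a$ that this test spoils at most $t^{0.95}$ sets of that model.

From the $a$th model, discard the spoiled sets, the sets containing a vertex of large degree in $F_a$, the sets not contained in $R_a$, and the last set of each class. In total, at least $(m-t^{0.97})/p>t$ disjoint connected sets remain.

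Two of these are adjacent if they belong to the same model or are both rooted. Otherwise one of them, say $B$, catches the class of the other, say $B'$. If they were nonadjacent, a marked pair of $B'$ would lie in $M(B)$, and $B'$ would have been discarded. So $h(G)>t$, a contradiction.
\end{proof}

\section{Finding a Model that Touches Twice}\label{s:RS}

Write $w^+(H)=w(H)+w(H\cap S)$. A set $H$ is \emph{tame} if $w^+(H)\le(2+10\eps)\tau\alpha_w(H)$ for all weights $w$. Counting $S$ twice is what will later pay for its colors.

\begin{lem}\label{l:RS}
If $R$ is not rich, $H\subseteq R$, and $\alpha(H\sm S)$ is tiny, then $H$ is tame.
\end{lem}

Let $a\ge1$ be a tiny bound on $\alpha(H\sm S)$. Put $S_0=H\cap S$ and $m'=m+t^{0.9}$. As $R$ is not rich, $|S_0|<m$. It suffices to prove that
\begin{equation}\label{e:goal}
w(X_0)\le 2(m'-|S_0|)\alpha_w(X_0)+2\sum_{v\in S_0}\alpha_w(X_0\sm N(v))+\eps\tau
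\end{equation}
whenever $X_0\subseteq H\sm S$, $|X_0|\le4a\tau$, and $w:X_0\to\{1,\dots,b\}$ with $b$ tiny. Indeed, unit weights then show that $|H\sm S|\le 3a\tau$. Arbitrary weights that are not all zero on $H\sm S$ can be scaled so that $\alpha_w(H\sm S)=a/\eps$. Rounding them down on $H\sm S$ costs at most $3\eps\tau\alpha_w(H)$. Finally, $\alpha_w(X_0\sm N(v))\le\alpha_w(H)-w(v)$ for $v\in S_0$.

\subsection{The Process}

Put $k=\eps\tau/(10ab^2)$ and $\delta=\exp(-\sqrt{\log t})$. A \emph{state} consists of a set $X\subseteq X_0$ with positive integer weights $w$, and a clique model $B_1,\dots,B_s$ outside $X$ with $s<m$. Initially $X=X_0$ and the $B_i$ are the singletons of $S_0$. Let $N_i=N(B_i)\cap X$ and
$$\Phi=w(X)-2(m'-s)\alpha_w(X)-2\sum_{i=1}^s\alpha_w(X\sm N_i).$$
We drop $B_i$ whenever $N_i=\emptyset$, which does not change $\Phi$. A \emph{cluster} is a component of the set of vertices of $X$ of a given weight. There are at most $ab$ clusters. While $X\ne\emptyset$, we apply the first available rule.

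\begin{description}
\item[Extend.] Suppose a connected $P\subseteq X$ meets $N_i$ and
$$w(P)\le2\alpha_w(X\sm N_i)-2\alpha_w(X\sm(N_i\cup N[P])).$$
Move $P$ from $X$ to $B_i$. This does not decrease $\Phi$.
\item[Delete.] Delete a vertex $v$ that has fewer than $k$ neighbors in $X$ of weight at least $w(v)$.
\item[Split.] Suppose $X$ has a partition $(X_1,X_2,Z)$ with $|X_1|,|X_2|\ge k/2$ and $|Z|\le\delta\tau$, in which every vertex of $X_1$ has at most $\delta\tau$ neighbors in $X_2$. Delete $Z$. For each union $M$ of clusters, take a heaviest independent set in $X_1\sm M$ and delete its neighbors from $X_2$. Continue separately on $X_1$ and $X_2$.
\end{description}

If Extend is unavailable, then the following holds. Let $P$ be connected and meet $N_i$, let $J$ be a heaviest independent set in $X\sm(N_i\cup N[P])$, and let $Y\subseteq (X\cap N[P])\sm N_i$ be independent. Since $Y\cup(J\sm N(Y))$ is independent,
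\begin{equation}\label{e:closed}
w(Y)-w(J\cap N(Y))<w(P)/2.\qquad\text{In particular, } w(Y)<w(P)/2\text{ if }Y\subseteq P.
\end{equation}
Let $\iota(v)=\{i:v\in N_i\}$. Taking $P=\{u,v\}$ gives
\begin{equation}\label{e:nested}
\iota(u)\subseteq\iota(v)\quad\text{whenever $uv$ is an edge of $X$ and }w(u)\le w(v).
\end{equation}
So each $N_i$ is a union of clusters. Hence at a split, $\Phi$ is at most the sum of the two new potentials and the deleted weight.

An \emph{egg} is a connected set $B\subseteq X$ with $w(B)\le2\alpha_w(B)$, together with marked pairs such that every $N_i$ contains one. Every connected bipartite set satisfies this inequality.

A \emph{near-clique} is a pair $(Q,Z)$ of disjoint subsets of $X$ such that:
\begin{itemize}
\item $|Q|\ge k/2$, $|Z|\le t^{0.9}$, and each vertex of $Q$ has at most $t^{0.4}$ non-neighbors in $Q$;
\item for each $M\in\{\emptyset,N_1,\dots,N_s\}$, either $Q\subseteq M$ or every heaviest independent set in $X\sm M$ meets $Q\cup Z$.
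\end{itemize}

\begin{lem}\label{l:local}
If $X\neq\emptyset$ and none of the three rules applies, then there is a random object, always an egg or a near-clique, such that each test spoils it with probability at most $2t^{-0.1}$. (Only eggs can be spoiled.)
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:RS} assuming Lemma~\ref{l:local}]
When no rule applies, draw the object from Lemma~\ref{l:local}. If it is an egg $B$, remove it from $X$ and append it to the model. Since $\alpha_w(X\sm N[B])\le\alpha_w(X)-\alpha_w(B)$, this does not decrease $\Phi$. If there are now $m$ sets, \emph{halt}.

Suppose it is a near-clique $(Q,Z)$, and let $d$ be the number of $i$ with $Q\subseteq N_i$. If $|Q|\le2(m'-d)$, delete $Z$, \emph{lower} all weights on $Q$ by one, and remove vertices of weight zero. The terms $\alpha_w(X)$ and $\alpha_w(X\sm N_i)$ with $Q\not\subseteq N_i$ each drop by at least one. So $\Phi$ decreases by at most $w(Z)$.

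If $|Q|>2(m'-d)$, keep only those $d$ sets. Append $m-d$ disjoint marked edges, each dominating $Q$, and \emph{halt}. To choose each edge, take any unused vertex of $Q$ and a uniformly random unused neighbor in $Q$ that shares no non-neighbor in $Q$ with it. There are at least $t^{0.9}$ choices.

Suppose some run never halts. All its branches end with $X=\emptyset$ and $\Phi=0$, so the initial potential is at most the total deleted weight. The numbers of splits and lowerings are tiny, since the sets involved have size at least $k/2$. These steps delete weight $o(\tau)$, and the splits cut $o(k^2)$ edges. The set $D$ of vertices removed by Delete at a given weight spans at most $k|D|+o(k^2)$ edges, because weights never increase. By Tur\'an's theorem, $|D|\le3ak$. So the deleted weight is at most $3akb^2+o(\tau)\le\eps\tau$, which proves \eqref{e:goal}.

We may thus assume that every run halts. We show that the final sets form a marked model. Then $R$ is rich, a contradiction.

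An egg has at most $2ab$ vertices. Later extensions add at most $2ab$ vertices to it, since $\alpha_w(X\sm N_i)$ never increases. So all the sets have tiny size.

The lowerings divide the halting branch into a tiny number of phases. In each phase the clusters only shrink and split, so they form a laminar family. Its minimal members of a given weight are pairwise nonadjacent, so there are at most $ab$ minimal members. Assign to each vertex present in the phase a minimal member inside the smallest cluster containing that vertex. The label of a vertex records these assignments over all phases, and also whether it lies in the final set $Q$, if there is one. The logarithm of the number of labels is tiny. At any time, two vertices of $X$ with the same label lie in the same cluster. When an egg is appended, every $N_i$ is a union of clusters, and all later marked vertices are still in $X$. This gives the required adjacencies. For the final marked edges they hold because every earlier set dominates $Q$.
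\end{proof}

\subsection{Proof of Lemma~\ref{l:local}}

All sets and neighborhoods are now taken in $X$. If some $x$ lies in every $N_i$, take $x$ and a random neighbor of weight at least $w(x)$. By \eqref{e:nested}, this marked edge is an egg. So assume that no vertex lies in every $N_i$. Then no edge meets every $N_i$ either.

A vertex $v$ of a set $T$ is \emph{lonely} in $T$ if $T\cap N_i=\{v\}$ for some $i$.

\begin{claim}\label{c:lonely}
An induced path with lonely ends has an odd number of vertices. A connected set has at most two lonely vertices.
\end{claim}
\begin{proof}
If the path had an even number of vertices, each of its two color classes would avoid a set $N_i$ that meets the path. The heavier class would violate \eqref{e:closed}.

Let $T$ be a minimal connected set containing three lonely vertices $x_1,x_2,x_3$. Then $T$ is a path, a subdivided claw, or a triangle with three attached paths (possibly of length zero). In the last case, the three paths between the $x_i$ cannot all have odd order. So $T$ is a tree, and the $x_i$ lie in the same color class $A$. Put $\sigma=w(A)-w(T\sm A)$. Applying \eqref{e:closed} to $P=T$ and $Y=A-x_i$ gives $\sigma<2w(x_i)$ for each $i$. Let $x_2,x_3$ be leaves. Applying \eqref{e:closed} to $P=T-x_2-x_3$ and $Y=T\sm A$ gives $\sigma>w(x_2)+w(x_3)$, a contradiction.
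\end{proof}

In a minimal connected set meeting every $N_i$, all non-cutvertices are lonely. So such a set is an induced path, and its lonely vertices are exactly its ends.

\subsubsection*{Choosing a path}

Start a set $W_0$ with a random vertex. While $|X\sm N[W_0]|\ge k/2$, more than $\delta\tau$ vertices of $N(W_0)$ have more than $\delta\tau$ neighbors outside $N[W_0]$, since Split is unavailable. Add a random such vertex and a random such neighbor. This happens at most $a$ times, as the added neighbors are independent. Then, from each cluster of size at least $k$, add a random new vertex adjacent to $W_0$. The heaviest vertex of each $N_i$ lies in such a cluster. So $W_0$ is connected, has tiny size, and meets every $N_i$. Each of its vertices was drawn uniformly from at least $\delta\tau$ options.

A \emph{twin of $v$ over $W$} is a vertex outside $W_0$ that lies in the cluster of $v$ and has the same neighbors in $W$. We condition on every $v\in W_0$ having at least $t^{0.8}$ twins over $W_0-v$. This has probability $1-o(1)$. Indeed, at most $|X|^{r-1}t^{0.8+o(1)}$ sequences of a tiny length $r$ fail it, and each has probability at most $(\delta\tau)^{-r}$.

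Consider the induced paths that meet every $N_i$, have interior in $W_0$, and whose ends each have at least $t^{0.8}$ twins over the interior. The set $W_0$ contains one. Choose such a path $U=v_1\dots v_\ell$ with $\ell$ minimum, and then with the total weight of its ends minimum. Its ends $x=v_1$ and $x'=v_\ell$ are lonely, and $\ell\ge3$ is odd.

Let $W$ be the interior of $U$, and let $C,C'$ be the sets of twins of $x,x'$ over $W$. By \eqref{e:nested}, there are no edges between $C$ and $C'$. So from now on $x$ and $x'$ may be any vertices of $C$ and $C'$. Let $Z$ consist of $W_0$ and all vertices with fewer than $t^{0.8}$ twins over $W$. Then $|Z|\le t^{0.8+o(1)}$, and $Z$ avoids $C\cup C'$.

Call $N_i$ a \emph{left set} if $N_i\cap U=\{x\}$, and a \emph{right set} if $N_i\cap U=\{x'\}$. These are the \emph{end sets}. Every other $N_i$ meets $U$ twice. Let $A=\{v_1,v_3,\dots,v_\ell\}$, $E=U\sm A$ and $\sigma=w(A)-w(E)$. As in Claim~\ref{c:lonely}, \eqref{e:closed} gives
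\begin{equation}\label{e:sigma}
\sigma/2<w(x)<\sigma\quad\text{and}\quad\sigma/2<w(x')<\sigma.
\end{equation}

\begin{claim}\label{c:adj}
Let $y\notin Z$ be adjacent to $x$, lie in a left set, and have a neighbor in $E$. Then $N(y)\cap U=\{x,v_2\}$. If $y$ lies in every left set, then also $w(y)\ge w(x)$.
\end{claim}
\begin{proof}
Suppose first that $y$ lies in every left set. If it also lay in every right set, then $\iota(x)\subseteq\iota(y)$ by \eqref{e:nested}, and $W+y$ would meet every $N_i$. It would contain a shorter choice for $U$, with $y$ as an end. So both $y$ and $x'$ are lonely in $U-x+y$. A minimal connected subset meeting every $N_i$ is then a path from $y$ to $x'$. Both conclusions follow from the choice of $U$.

Otherwise $\iota(y)\subseteq\iota(x)$, so $y$ lies in no right set. Let $v_r$ be its last neighbor on $U$. Claim~\ref{c:lonely} applied to $yv_r\dots v_\ell$ shows that $r$ is even. If $r\ge4$, then $xyv_r\dots v_\ell$ contradicts that claim.
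\end{proof}

\subsubsection*{The neighbors of an end}

Let $Q$ consist of $C$ and all vertices outside $Z$ that have weight at least $w(x)$ and at least $\delta|C|$ neighbors in $C$. Since Delete is unavailable, averaging over $C$ gives $|Q|\ge k-\delta|X|-|Z|\ge k/2$. By \eqref{e:nested}, every $N_i$ containing $x$ contains $Q$.

If some $q\in Q$ has no neighbor in $E$, put $Y_0=\{q\}$ and $C_0=C\cap N(q)$. Otherwise Claim~\ref{c:adj} shows that $v_2$ is the only neighbor in $U-x$ of each vertex of $Q$.

In this second case, suppose that some $q\in Q$ has more than $t^{0.4}$ non-neighbors in $Q$. Choose one of them, $q'$, at random, and choose distinct $x',x''\in C'$ at random. By \eqref{e:sigma}, the independent set $A-x+q+q'$ has at least half the weight of $U-x+q+q'+x''$. Mark $\{q,q'\}$, $\{x',x''\}$ and all pairs in $W$. This gives the required egg.

So assume that there is no such $q$. We are done if $(Q,Z)$ is a near-clique. If it is not, there is a set $M$ avoiding $C$ such that some heaviest independent set $I$ of $X\sm M$ avoids $Q\cup Z$. Every $x\in C$ then satisfies $w(I\cap N(x))\ge w(x)$. The set $Y_0=I\cap N(x)$ is the same for all $x$ in some $C_0\subseteq C$ with $|C_0|\ge2^{-a}|C|\ge\delta|C|$. Since $Y_0$ avoids $Q\cup Z$, its vertices are lighter than $x$. By \eqref{e:closed} with $P=Y_0+x$, it meets every $N_i$ containing $x$.

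In both remaining cases we have an independent set $Y_0$ outside $Z$, complete to a set $C_0\subseteq C$ with $|C_0|\ge t^{0.7}$. It meets every $N_i$ containing $x$. Either it has no neighbor in $E$, or all its vertices are lighter than $x$. By symmetry we may assume that we have such sets $Y_0',C_0'$ for $x'$.

\subsubsection*{Building the egg}

We will choose $x\in C_0$ and $x'\in C_0'$ at random. We mark those pairs of the egg that lie in $U$. We also mark the pairs formed by $x$ or $x'$ and a vertex of the egg in a tiny set fixed before $x,x'$ are chosen. This set is $Y_0\cup Y_0'$, together with at most two vertices specified in Case 1, which $x,x'$ are chosen to avoid. A test therefore spoils the egg with probability $o(t^{-0.1})$. It remains to find the egg.

Let $Y\subseteq Y_0\cup Y_0'$ be minimal subject to meeting every end set. Each vertex of $Y$ is the only vertex of $Y$ in some end set, so $Y$ is independent by \eqref{e:nested}. Call $y\in Y$ \emph{skew} if it has a neighbor in $E$. If no vertex is skew, then $U\cup Y$ is bipartite and is an egg.

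A skew vertex $y\in Y_0$ is lighter than $x$, so $\iota(y)\subseteq\iota(x)$. By Claim~\ref{c:adj}, its neighbors on $U$ are $x$ and $v_2$, and some left set $N_1$ avoids it. There is at most one such $y$, since two of them and $x'$ would be lonely in their union with $U-x$. Let $O=X\sm N[U]$. Applying \eqref{e:closed} to $N_1$, $P=U$ and $A-x+y$, we obtain an independent set $K\subseteq (O\cap N(y))\sm N_1$ with
\begin{equation}\label{e:K}
w(y)-w(K)<w(x)-\sigma/2.
\end{equation}
The symmetric statements hold for $Y_0'$. Let $Y^-$ be the set of non-skew vertices of $Y$.

\medskip\noindent\textbf{Case 1: there is exactly one skew vertex, say $y\in Y_0$.}
Some left set avoids $Y^-$. Apply \eqref{e:closed} to this set and $E\cup Y^-$. With $P=U\cup Y^-$ we get $w(Y^-)<\sigma$. With $P=U$ we get an independent set $K^-\subseteq O\cap N(Y^-)$ such that $w(Y^-)-w(K^-)<\sigma/2$.

Suppose that for all choices of $x,x'$, the sets $K,K^-$ are disjoint and nonadjacent. By \eqref{e:sigma} and \eqref{e:K}, the set $A\cup K\cup K^-$ is heavier than $E\cup Y$, so their union is an egg.

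Otherwise, for some choice of $x,x'$, there is an induced path from $y$ to $Y^-$ whose interior $\Pi$ consists of one or two vertices of $O$. Fix this path, and let $z$ be a heaviest vertex of $\Pi$.

Suppose first that $z$ lies in every left set avoided by $Y^-$. Choose $x,x'$ afresh. If $z$ is adjacent to $x$ or $x'$, take a minimal subset of $Y^-+z$ meeting all end sets. Its union with $U$ is a bipartite egg. If not, then $A+z$ is independent and has at least half the weight of $U\cup Y^-\cup\Pi$, which is therefore an egg.

So, by \eqref{e:nested}, we may assume that a left set $N_j$ contains $y$ and avoids $Y^-\cup\Pi$. Let $\mathcal E$ be the family of end sets avoiding $y$. It includes $N_1$ and all right sets. Let $r$ be the first vertex of the path that lies in a member of $\mathcal E$; it exists by the minimality of $Y$. Let $P$ be the subpath from $y$ to $r$. Its second vertex $u$ avoids $N_j$, so $\iota(u)\subseteq\iota(y)$ and $u\ne r$.

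The vertex $y$ is lonely in $(U-x)\cup P$, so $r$ and $x'$ are not both lonely there. Thus, if $r$ lies in a left set of $\mathcal E$, then it lies in every right set. In any case $r$ lies in some right set. Hence $P$ has odd order, so $P=yur$. Also $r$ is not adjacent to $x$, by \eqref{e:nested}. If a left set in $\mathcal E$ avoided $r$, then $xyur$ would contradict Claim~\ref{c:lonely}. Therefore $r$ lies in every member of $\mathcal E$.

Choose $x,x'$ afresh. Still $r$ has no neighbor in $E+x$. If $v_i$ were its first neighbor on $U$, then $rv_i\dots v_2y$ would contradict Claim~\ref{c:lonely}, using $N_1$ and $N_j$. So $A+r$ is independent. Since $w(y)<\sigma$ and $w(u)<w(r)$, the set $U\cup P$ is an egg.

\medskip\noindent\textbf{Case 2: there are skew vertices $y\in Y_0$ and $y'\in Y_0'$.}
Let $N_1',K'$ be the analogues of $N_1,K$ for $y'$. Apply \eqref{e:closed} to a left set avoiding $Y^-$, with $P=(U-x')\cup(Y^-\cap Y_0)$ and the independent set $E\cup(Y^-\cap Y_0)$. This gives $w(Y^-\cap Y_0)<\sigma-w(x')$. By symmetry, $w(Y^-)<2\sigma-w(x)-w(x')$. Thus $U\cup Y\cup K^*$ is an egg whenever $K^*\subseteq O\cap N(\{y,y'\})$ is independent and
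\begin{equation}\label{e:Kstar}
w(y)+w(y')-w(K^*)\le\big(w(x)-\sigma/2\big)+\big(w(x')-\sigma/2\big).
\end{equation}
Both brackets are positive. Note that $y,y'\notin N_1\cup N_1'$.

Suppose that $y,y'$ have no common neighbor in $O$. If $y'$ has a neighbor $r\in O\cap N_1$, then $w(r)>w(y')+w(K\cap N(r))$ by \eqref{e:closed}. So $K^*=(K\sm N(r))+r$ satisfies \eqref{e:Kstar}. The case that $y$ has a neighbor in $O\cap N_1'$ is symmetric. Otherwise $K\cup K'$ avoids $N_1\cup N_1'$. An edge $uu'$ between $K$ and $K'$ would give a path $xyuu'y'x'$ contradicting Claim~\ref{c:lonely}. So $K^*=K\cup K'$ works.

Finally, let $u\in O$ be a common neighbor of $y,y'$. If $u\in N_1\cup N_1'$, then $w(u)>w(y)+w(y')$ and $K^*=\{u\}$ works. Otherwise $x,x'$ are lonely in $U^*=xyuy'x'$. Every $N_i$ meets $U^*$, since otherwise adding $v_2,v_3,\dots$ up to the first vertex of $N_i$ would create a third lonely vertex. Moreover $u$ is not lonely. As $\iota(y)\subseteq\iota(x)$ and $\iota(y')\subseteq\iota(x')$, every $N_i$ contains $x$ or $x'$.

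Let $Y^*\subseteq Y_0\cup Y_0'$ be minimal subject to meeting every $N_i$ that avoids $y$ and $y'$. It is independent. A vertex $v\in Y^*\cap Y_0$ is not adjacent to $y$. It is not adjacent to $y'$ either, since then $\iota(y')\subseteq\iota(v)\subseteq\iota(x)$, whereas $y'$ lies in a right set. By symmetry, $U^*\cup Y^*$ is bipartite, and so it is an egg. \qed

\section{Finding Scattered Independent Sets}\label{s:general}

We first pass from tiny local independence number to tiny independence number. In the next two lemmas, $R$ is not rich and $|R|/\tau$ is polylogarithmic.

\begin{lem}\label{l:cut}
Let $\rho\ge\log\log t$ be tiny. Let $H\subseteq R\sm S$ satisfy $\alpha(H\cap N(v))\le\rho$ for all $v\in H$. Then one can delete a $\lceil\tau/\rho\rceil$-colorable set and at most $|H|/\rho$ further vertices so that every remaining component of $H$ has tiny independence number.
\end{lem}
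\begin{proof}
Put $k=\tau/\rho$ and $k_1=k/\rho^4$. Repeatedly delete vertices of degree less than $k$; they form the colorable set. A maximal independent set in the rest has at most $\rho|H|/k$ vertices. Using their closed neighborhoods, partition the rest into at most $2\rho|H|/k$ cells, each of size at most $k$ and independence number at most $\rho$.

In each cell, repeatedly delete a cutset of size less than $k_1$ from a component. Then delete the components of size at most $k_1$. This costs at most $2\rho k_1$ vertices and leaves at most $\rho$ components, each $k_1$-connected. By Theorem~\ref{t:DM}, we can remove from each component $q=k_1/(8\rho)$ disjoint connected sets, each of size at most $2\rho$ and dominating what remains. Call these sets \emph{connectors} and call what remains a \emph{group}. The number $N\le2\rho^2|H|/k$ of groups is polylogarithmic. Each group has minimum degree at least $3k_1/4$.

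Put $k_2=k_1/\log(N+2)$. Split a collection of groups into two nonempty collections $T_1,T_2$ whenever the edges between them can be covered by $k_2\min(|T_1|,|T_2|)$ vertices. Repeat this while possible, always using the original groups. Charging each cover to the smaller side shows that the covers have total size $O(k_1N)$. So deleting them and the connectors keeps the total within $|H|/\rho$. It remains to show that each final collection $T$ has tiny size.

Add to the union of the groups in $T$ one terminal complete to each group. Apply Theorem~\ref{t:LR} with $\phi=k_2/|T|$. For a terminal $g$, let $P_g$ be a random flow path from $g$ to a uniformly random terminal. For some tiny $b\ge1$, every non-terminal $v$ satisfies $\sum_g\Pr(v\in P_g)\le b/k$. So for at least half of the terminals, $P_g$ has at most $2b$ non-terminals in expectation.

Put $q'=q/(100b^2)$ and $r=\lceil m/q'\rceil$. Suppose that $|T|\ge r^2$. Assign distinct terminals from this half to the pairs in $\{1,\dots,r\}$. For each $\beta\le r$, order the terminals whose pairs contain $\beta$, and call each two consecutive ones a \emph{demand} of $\beta$. A terminal lies in at most four demands. For each demand $gg'$, sample $4q'$ paths independently, each inside a copy of $P_g\cup P_{g'}$ with a common random end.

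Each non-terminal has expected load at most $16q'b/k$. Discard the paths with more than $16b$ non-terminals, and then those that share a non-terminal with another remaining path. Each path survives with probability at least $1/2$. By McDiarmid's inequality, we may assume that every demand keeps $q'$ paths and that at most $q/3$ vertices of each group are used.

For each $\beta$, form $q'$ connected sets, each taking one path from every demand of $\beta$. In each set, replace every terminal by a private connector of its group. Add a marked edge in each group whose pair contains $\beta$, formed by an unused vertex and a random unused neighbor. Label the vertices by their groups. Any two sets have marked edges and connectors in a common group. We obtain a marked model, so $R$ is rich, a contradiction.
\end{proof}

Now fix $\rho=(\log\log t)^2$. Consider weights that are positive, with polylogarithmic reciprocals, outside $S$. A connected set $T$ is \emph{contractible} if it contains an independent set $Y$ and a vertex $y_0\in Y$ such that
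$$|Y|\ge2,\qquad w(Y)\le1,\qquad T\cap S\subseteq\{y_0\},\qquad w(T\sm Y)\le w(Y-y_0)/\rho,$$
where $y_0$ is a heaviest vertex of $Y$ unless $y_0\in S$.

\begin{lem}\label{l:stable}
If $H\subseteq R$ has no contractible subset and $\alpha_w(H)<1$, then $w^+(H)\le(2+O(\eps))\tau$.
\end{lem}
\begin{proof}
Group the weights on $H\sm S$ into intervals of ratio $\rho^2$, and delete the lightest residue class of intervals modulo $\lceil1/\eps\rceil$. This leaves $O(\log\log t)$ \emph{bands}. Weights within a band have tiny ratio, and weights in different bands have ratio at least $\rho^2$.

Let $H'$ be a band. Its independence number is polylogarithmic. Repeatedly grow a ball $B$ in what remains of $H'$ until the next layer has weight at most $\eps(w(B)+w(H')/\alpha(H'))$. Delete this layer and set the ball aside. Each radius is $O(\eps^{-1}\log\log t)<\rho/3$. There are at most $\alpha(H')$ balls, so this costs at most $2\eps w(H')$.

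Neighborhoods in a band have tiny independence number, since a large induced star would be contractible. Apply Lemma~\ref{l:cut} to each band with a sufficiently large tiny parameter. Altogether we have deleted weight $O(\eps)w(H)+o(\tau)$. Every remaining component $P$ of a band has tiny independence number and lies in one ball. Its neighbors in $S$ and in heavier bands form a clique $Q$. Indeed, two nonadjacent ones, joined by a path through the ball, would form a contractible set. By Lemma~\ref{l:RS}, $P\cup Q$ is tame, and so is $H\cap S$.

Thus what remains is built from tame graphs by gluing along cliques. It suffices to check that such gluing preserves tameness. Suppose $P\cup Q$ is glued to $H_2$ along $Q$, and let $w$ be any weights. Let $w_1=w$ on $P$, let $w_1(u)=\min\{w(u),\alpha_w(P)-\alpha_w(P\sm N(u))\}$ on $Q$, and let $w_1=0$ elsewhere. Then $\alpha_{w_1}(P\cup Q)=\alpha_w(P)$ and $\alpha_w(P\cup H_2)\ge\alpha_w(P)+\alpha_{w-w_1}(H_2)$. Now add the inequalities for $w_1$ and $w-w_1$.
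\end{proof}

\begin{lem}\label{l:weighted}
There is an absolute constant $C$ such that the following holds. Suppose that all weights are polylogarithmic, as are their reciprocals outside $S$, and that $w^+(V(G))\ge(2+C\eps)t$. Then there is a random independent set $I$ of polylogarithmic size with $\E w(I)\ge1-2\eps$ and
$$\Pr(J\subseteq I)\le(\eps t)^{-1}t^{-0.005(|J|-1)}\quad\text{for all nonempty }J.$$
\end{lem}
\begin{proof}
We contract $G$ in $r=\lceil|V(G)|/(\eps^2t)\rceil$ rounds. Each current vertex has a \emph{yolk}, which is an independent set of original vertices, and its weight is that of its yolk. Initially the yolk of $v$ is $\{v\}$.

In each round, assign the vertices independently and uniformly to $1/p$ parts. In each part, contract a largest family of disjoint contractible sets. The new yolk is the union of the yolks of $Y$, and the new vertex belongs to $S$ if $y_0$ did. The result is again a rooted graph, and yolks have polylogarithmic size. Whenever an original vertex lies in a yolk of $Y-y_0$, the weight of its yolk doubles or it enters $S$. This happens $O(\log\log t)$ times. Hence only an $o(1)$ fraction of the weight is ever lost.

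Let $R$ be the first part in a uniformly random round, before contraction. Let $\nu$ be the largest number of disjoint contractible sets in $R$. Each contraction reduces the number of vertices, so $\E\nu\le p|V(G)|/r\le\eps^2\tau$. By Lemma~\ref{l:lift} and the inequalities of Markov and Chernoff, with probability at least $1-2\eps$ the following hold: $R$ is not rich, $|R|/\tau$ is polylogarithmic, $\nu\le\eps\tau$, and $w^+(R)\ge(2+(C-1)\eps)\tau$.

Remove from $R$, one at a time, minimal independent sets of weight at least one. Stop after $\eps\tau$ sets, or when there are no more. In the event above, the removed sets have total weight at least $\eps\tau$. Indeed, suppose we stop early, leaving $H$. Deleting a maximal family of disjoint contractible sets from $H$ reduces $w^+$ by at most $4\nu$. So $w^+(H)\le(2+O(\eps))\tau$ by Lemma~\ref{l:stable}, and the assertion follows for large $C$.

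Pad the list with empty sets to length $\eps\tau$. Choose a member uniformly, and let $I$ be the union of its yolks. Then $\E w(I)\ge1-2\eps$.

Let $|J|=j$, and follow the current vertices whose yolks meet $J$. Two of them can merge only if they receive the same part. Each merger can be specified in at most $rj^2$ ways and costs a factor $p$. Each vertex left at the end lies in $R$ with probability $p$. So $J$ is covered by the yolks of $R$ with probability at most $p^j(1+rj^2)^{j-1}$. At most one listed set covers $J$, which gives a further factor $1/(\eps\tau)$. We may assume that $j$ is polylogarithmic, so the bound follows.
\end{proof}

\section{Coloring Small Graphs}\label{s:small}

A random independent set $I$ of polylogarithmic size is \emph{$\pi$-scattered} if $\Pr(J\subseteq I)\le\pi^{|J|-1}/t$ whenever $|J|\ge2$. A function $q$ is \emph{$\pi$-feasible} on $X$ if some $\pi$-scattered $I\subseteq X$ has $\Pr(v\in I)\ge q(v)$ for all $v\in X$. By deleting vertices at random, we can make these equalities.

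In the next two lemmas, $q$ is $\pi$-feasible on $X$, where $\pi\le t^{-c}$ for a fixed $c>0$. The quantities $|X|/t$, $tq(v)$, $1/(tq(v))$ and $\Lambda\ge\log t$ are polylogarithmic.

\begin{lem}\label{l:thin}
Let $X'\subseteq X$ be random. Suppose that $\Pr(J\subseteq X')=(1\pm t^{-c/2})\prod_{v\in J}\gamma(v)$ for all $J$ of polylogarithmic size, where $\gamma(v)\le1$ and $1/\gamma(v)$ is polylogarithmic. Then for some polylogarithmic $\Lambda'$, with probability $1-o(1)$, the function $(1-1/\Lambda)q/\gamma$ is $\pi\Lambda'$-feasible on all but $t/\Lambda$ vertices of $X'$. The bound on $|I|$ does not increase.
\end{lem}
\begin{proof}
Let $\mu$ be the law of $I$, with $|I|\le a$ and marginals exactly $q$. Write $\mu[J]$ for the mass of the sets containing $J$, and put $\gamma_0=\min\gamma$. Define $\mu'(I)=\mu(I)/\prod_{v\in I}\gamma(v)$ if $I\subseteq X'$, and $\mu'(I)=0$ otherwise.

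We have $\sum_{|J|=j}\mu[J]\le a^j$ and $\sum_{J\ni v,|J|=j}\mu[J]\le q(v)a^{j-1}$. Expand second moments according to the intersection of two sets. Conditioned on $v\in X'$, the variable $\mu'[v]\gamma(v)/q(v)$ has mean $1+O(t^{-c/2})$ and variance at most
$$O(t^{-c/2})+2q(v)^{-2}\sum_{J\ni v,\,|J|\ge2}\mu[J]^2\gamma_0^{1-|J|}=t^{-\Omega(1)}.$$
The total mass of $\mu'$ likewise has mean $1+O(t^{-c/2})$ and variance $t^{-\Omega(1)}$. So with probability $1-o(1)$, the total mass and all but $t^{1-\Omega(1)}$ of these variables are $1\pm t^{-\Omega(1)}$.

Call $J$ \emph{heavy} if $|J|\ge2$ and $\mu'[J]>(\pi\Lambda')^{|J|-1}/t$. Since $\E\mu'[J]^2\le2\sum_{J'\supseteq J}\mu[J']^2\gamma_0^{-|J'|}$, the expected mass of the sets containing a heavy set is at most
$$\sum_{|J|\ge2}t(\pi\Lambda')^{1-|J|}\,\E\mu'[J]^2\le2\sum_{j\ge2}(2a/\gamma_0)^j\Lambda'^{\,1-j}.$$
For large polylogarithmic $\Lambda'$, this mass is at most $\Lambda'^{-1/2}$ with probability $1-o(1)$. Remove it. Then at most $t/(2\Lambda)$ vertices $v$ lose more than $q(v)/(2\Lambda)$ of their marginal. Finally, scale down or add mass on the empty set to obtain a probability measure.
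\end{proof}

\begin{lem}\label{l:nibble}
If $|L(v)|q(v)\ge1+\eps$ for all $v\in X$, then there is a random partial $L$-coloring that always leaves at most $t/\Lambda$ vertices uncolored, and in which every color class is $t^{-c/2}$-scattered.
\end{lem}
\begin{proof}
We color in rounds. At the start of a round, trim the lists and the marginals so that $|L(v)|q(v)=1+\eps$. Activate each color independently with probability $\eps/(1+\eps)$. Each active color draws its own copy of $I$ and is offered to the vertices of that copy that have it in their lists. A vertex accepts any one offer. Remove the active colors from all lists.

Let $X'$ be the uncolored set. The colors act independently, and two vertices lie together in $I$ with probability at most $\pi/t$. So inclusion--exclusion gives $\Pr(J\subseteq X')=(1\pm t^{-\Omega(1)})e^{-\eps|J|}$ for $J$ of polylogarithmic size. With probability $1-o(1)$, we have $|X'|\le e^{-\eps/2}|X|$ by Chebyshev's inequality, each list keeps a fraction $(1-o(1))/(1+\eps)$ of its colors, and Lemma~\ref{l:thin} holds with $\Lambda^2$ in place of $\Lambda$. Condition on this and discard the exceptional vertices. The new value of $|L(v)|q(v)$ is at least $(1-o(1))e^\eps\ge1+\eps$.

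After $O(\log\log t)$ rounds, at most $t/\Lambda$ vertices are uncolored or discarded. Over all rounds, $\pi$ grows by a factor $t^{o(1)}$. Each conditioning at most doubles probabilities in its round, so the classes are scattered as claimed.
\end{proof}

The next lemma recovers the colors lost to $S$. Each vertex of $S$ absorbs an independent set of its neighbors, and Lemma~\ref{l:weighted} counts these sets twice.

\begin{lem}\label{l:demand}
If $(G,S)$ is a small rooted graph, then $1/((2+O(\eps))t-d_S(v))$ is $t^{-c}$-feasible on $X=V(G)\sm S$, for some $c=c(\eps)>0$.
\end{lem}
\begin{proof}
Suppose that $q=0$, or that $q$ is $t^{-c}$-feasible with $1/(3t)\le q\le1/t$. We show that
$$q^*(v)=\frac{1+d_S(v)q(v)}{(2+C'\eps)t}$$
is $t^{-c^*}$-feasible, where $C'$ is absolute and $c^*>0$ depends only on $c$. Since $d_S\le t$, iterating this $O(\log(1/\eps))$ times from $q=0$ proves the lemma.

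By minimax, it suffices to find, for each $w$, a scattered $I$ with $\E w(I)\ge\sum_vw(v)q^*(v)$. Scale $w$ so that $\sum_v w(v)(1+d_S(v)q(v))=(2+C'\eps/2)t$. It then suffices to achieve $\E w(I)\ge1-2\eps$. A vertex of weight at least one does this by itself, so assume that $w<1$.

Put $v$ in $X'$ independently with probability $d_S(v)q(v)/(1+2\eps)$, omitting the vertices for which this is less than $\eps$. By Lemmas~\ref{l:thin} and~\ref{l:nibble}, with probability $1-o(1)$ we can color all but $o(t)$ vertices of $X'$ from the lists $N(v)\cap S$. Conditioning also on the concentration of $w(X')$, we obtain disjoint $t^{-c/4}$-scattered sets $I_s\subseteq N(s)$, for $s\in S$, with
$$\sum_sw(I_s)\ge\sum_vw(v)d_S(v)q(v)-O(\eps)t.$$

Contract each $I_s$ into $s$ and give $s$ the weight $w(I_s)$. Delete the vertices outside $S$ of weight less than $\eps t/|X|$. For large $C'$, Lemma~\ref{l:weighted} applies. The set it gives contains at most one $s\in S$. Replace $s$ by $I_s$ to obtain $I$.

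A nonempty set $J'$ lies in a single $I_s$ with probability at most $t^{-c(|J'|-1)/4}$. To bound $\Pr(J\subseteq I)$, sum over the $2^{|J|}$ choices for the part $J'$ of $J$ that lies in some $I_s$, and apply Lemma~\ref{l:weighted} to the image of $J$. This shows that $I$ is $t^{-c^*}$-scattered with $c^*=\min(c/8,0.002)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
Let $X'$ be the random set. Consider lists of sizes $\gamma((2+C\eps)t-d_S(v))$, where $C$ is a large absolute constant. Let $u(X')$ be the maximum, over all such lists, of the least number of vertices left uncolored by a partial coloring. By Lemmas~\ref{l:demand}, \ref{l:thin} and~\ref{l:nibble}, $u(X')\le\eps\gamma t/4$ with probability $1-o(1)$. Changing one vertex of $X'$ changes $u$ by at most one. By McDiarmid's inequality, $u(X')\le\eps\gamma t/2$ with probability at least $1-\exp(-t^{1/2})$.

Now enlarge $C$. Given the lists, reserve each color with probability $\eps$. Color all but $\eps\gamma t/2$ vertices with unreserved colors, and finish greedily with reserved ones.
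\end{proof}

\section{Coloring Graphs of Quasi-Polynomial Order}\label{s:medium}

\begin{lem}\label{l:parts}
Let $\lambda\ge\log t$ be polylogarithmic. Let $H$ have $n$ vertices, maximum degree at most $t\lambda$, and $h(H)\le t$. Then $V(H)$ has a partition into parts of size at most $t\lambda^{O(1)}$ with $O(tn/\lambda)$ edges between parts.
\end{lem}
\begin{proof}
Put $\Lambda=\lambda^{10}$. Take a maximal family of edge-disjoint $(t/\lambda^4)$-connected subgraphs, each with at most $t\Lambda$ vertices, and call them \emph{districts}. By Theorems~\ref{t:KT}--\ref{t:Mader}, they cover all but $tn/\lambda$ edges. Each vertex lies in at most $\lambda^5$ districts, and there are $N\le n\Lambda/t$ districts. Put
$$q=t/\Lambda^{20},\qquad q_0=q/\Lambda^3,\qquad q_1=q_0/\Lambda^6,\qquad q_2=q_1/\Lambda^{30}.$$
Let $\Gamma$ be the graph on the districts in which two are adjacent if they share at least $q_1$ vertices. By Hall's theorem, we can give each edge of $\Gamma$ its own $q_2$ vertices of the intersection. Declare these vertices \emph{used}.

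Consider the districts in turn. A district \emph{fails} if more than $t/(2\Lambda)$ of its vertices are used. Otherwise, choose $q$ disjoint connected sets of unused vertices, each dominating the district and of size at most $\Lambda^5$. Call them \emph{connectors}, and declare them used. Each is obtained by choosing a dominating set greedily and joining it by shortest paths. At most $2n/\Lambda^{14}$ vertices are used in all. Hence the failed districts contain $O(n/\Lambda^{11})$ vertices.

Remove the failed districts from $\Gamma$. For each edge of $\Gamma$, add its own vertices to the first $q_2$ connectors at one end, one vertex to each. These connectors become adjacent to all connectors at the other end. Connectors of the same district are also adjacent. So $q_2h(\Gamma)\le t$. By Theorem~\ref{t:AST}, deleting at most $N/\Lambda^3$ districts leaves components of polylogarithmic size. The deleted districts contain at most $n/\Lambda$ vertices.

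Let $T$ be the set of unused vertices $v$ that lie in two unfailed districts $a_v,b_v$ that are nonadjacent in $\Gamma$. We claim that $|T|=O(n/\Lambda)$. Put $T_b=\{v:b_v=b\}$. After discarding at most $n/\Lambda$ vertices, every nonempty $T_b$ has size at least $t/\Lambda^2$.

Attach each $v\in T$ to a random one of the first $q_0$ connectors of $a_v$. This gives at most $Nq_0$ \emph{pieces}. If $T_b\neq\emptyset$, attach each other connector $B$ of $b$ to the piece of a random vertex $v\in T_b$. Each pair $(B,u)$ with $u\in T_b$ then joins the pieces of $v$ and $u$. With probability at least $1/2$, we have $a_u\ne a_v$. Given this and the two pieces, the expected number of other such pairs that give the same ordered pair of pieces is at most
$$q\cdot\frac{t\Lambda}{q_0}\cdot\frac{\Lambda^2}{t}\cdot\frac{q_1}{q_0}+\frac{4q\Lambda^2}{t}\le2.$$
The first term counts pairs from other districts, and the second counts pairs from $b$. So the minor formed by the pieces has $\Omega(q|T|)$ edges in expectation. By Theorem~\ref{t:KT} it has at most $t\lambda Nq_0$ edges, which proves the claim.

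Make singleton parts of the used vertices, the vertices of $T$, and the vertices of failed or deleted districts. These meet $O(tn/\lambda)$ edges. Vertices in no district also become singletons. All districts containing any other vertex lie in one remaining component of $\Gamma$. Partition these vertices accordingly.
\end{proof}

Let $(G,S)$ be a rooted graph and $X=V(G)\sm S$. A \emph{layout} is a sequence of disjoint sets $X_1,X_2,\ldots\subseteq X$, with each $|X_j|/t$ polylogarithmic, that has the following property. For each $j$ there is a clique model disjoint from $X_j$ such that every $v\in X_j$ has at most $d_j(v)+2\eps t$ neighbors in $S\cup X_1\cup\dots\cup X_{j-1}$. Here $d_j(v)$ is the number of sets of the model adjacent to $v$.

\begin{lem}\label{l:order}
For all positive weights on $X$, some layout covers all but an $O(\eps)$ fraction of the weight.
\end{lem}
\begin{proof}
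Put $\lambda=\log t$. Order $X$ so that every vertex has at most $t\lambda$ earlier neighbors. Working backwards, add to each weight $1/(2t\lambda)$ times the new weights of the later neighbors. This at most doubles the total, so we may use the new weights. For every $K\ge1$, each $v$ now has at most $3t\lambda K$ neighbors of weight at least $w(v)/K$.

Group the weights into intervals of ratio $\lambda^4$, and delete the lightest residue class modulo $\lceil1/\eps\rceil$. We lay out the resulting bands from heaviest to lightest. Let $H$ be a band, let $\theta$ be its largest weight, and let $Z$ be the union of the heavier bands. Summing over all bands gives $\sum\theta|Z|\le2w(X)/\lambda^4$. So we can afford to delete $O(\lambda^3|Z|/\eps)$ vertices of $H$. First delete the vertices with more than $10t\lambda$ neighbors in $Z$. There are at most $|Z|$ of them, by Theorem~\ref{t:KT}.

Start with the singletons of $Z\cup S$ as \emph{classes}. A vertex of $H$ \emph{sees} a class if it has a neighbor in $Z\cup S$ belonging to that class. Suppose two nonadjacent classes are seen by the two ends of a path in $H$ with at most $\lambda^2$ vertices, and fewer than $t\lambda^3$ vertices of $H$ see both. Merge the two classes and the path, and remove the path from $H$. Repeat while possible.

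Classes meeting $S$ are pairwise adjacent, so there are at most $|Z|$ mergers. Each reduces the number of classes seen for fewer than $t\lambda^3$ vertices. So at most $\lambda^3|Z|/\eps$ remaining vertices lose more than $\eps t$ classes. We leave these out of the layout.

Apply Theorem~\ref{t:pad} to $H$, and leave out the vertices with a neighbor in another part. Also, independently with probability $\eps$, leave out each vertex of $H$ and attach it to a uniformly random class that it sees, if any. Two nonadjacent classes seen from the same part are both seen by at least $t\lambda^3$ vertices. They stay nonadjacent with probability at most $\exp(-\eps\lambda^2/11)$. Hence any $t+1$ or fewer classes seen from one part become a clique model with probability $1-o(1)$. In particular, a part sees at most $t$ classes. Leave out the parts whose classes do not become a clique model. The expected cost of these steps is $O(\eps)w(H)$.

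Finally, apply Lemma~\ref{l:parts} to $H$ with a sufficiently large polylogarithmic parameter. The weights in $H$ have polylogarithmic ratio. So the vertices with more than $\eps t$ neighbors in other parts of this partition have weight at most $\eps w(H)$. Leave them out too. The common refinement of the two partitions, in any order, lays out the rest of the band.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:medium}]
By Lemma~\ref{l:order} and minimax, there is a random layout that covers each vertex with probability $1-O(\eps)$. Sampling gives a polylogarithmic number $M$ of layouts such that each vertex is covered by $(1-O(\eps))M$ of them.

Let each vertex of the $\gamma$-random set choose uniformly a layout that covers it. The vertices choosing a given layout can be coupled to lie in a $\gamma'$-random set, where $\gamma'=(1+O(\eps))\gamma/M$. For each set $X_j$ of each layout, contract its clique model and apply Theorem~\ref{t:small}. With probability at least $1-\exp(-t^{1/3})$, the chosen subsets of all these sets are $\gamma'$-colorable, and each $v\in X_j$ has at most $\gamma'(d_j(v)-d_S(v)+3\eps t)$ chosen neighbors in earlier sets of the layout.

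Now let lists of sizes $\gamma((2+C\eps)t-d_S(v))$ be given. Divide the colors at random among the layouts, so that every list is divided almost equally. Color each layout in order with its own colors. For large $C$, every chosen $v\in X_j$ still has $\gamma'((2+\eps)t-d_j(v))$ colors when $X_j$ is reached.
\end{proof}

\section{Coloring Graphs of Arbitrary Order}\label{s:large}

Let $h(G)\le t$. A single division of the colors can no longer serve all the lists. Instead we let the division change slowly as we move through the graph. Put $\lambda=\log t$, $\ell=\lceil1/\eps\rceil$, $K=\ell^3$ and $D=t^{4K+7}$.

\begin{lem}\label{l:levels}
There is a level function $f:V(G)\to\{0,1,2,\dots\}$ with the following properties.
\begin{enumerate}
\item[(i)] Every $v$ has at most $D$ neighbors of level at least $f(v)-K$.
\item[(ii)] For each $j$ there is a family of internally disjoint paths, with ends above level $j$ and interiors at level $j$, such that the following holds. If two nonadjacent vertices above level $j$ are joined by a path with at most $\lambda^2$ internal vertices, all below level $j$, then they are joined by a path of the family.
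\end{enumerate}
\end{lem}
\begin{proof}
Start with $f=0$. If (i) fails at $v$, raise $v$ by one. If (ii) fails for a path, raise its interior to level $j$ and add it to the $j$th family. A path leaves its family when one of its internal vertices is raised.

At any time, let $n_j$ be the number of vertices of level at least $j$. Let $j\ge1$. By Theorem~\ref{t:KT}, at most $2t^2n_{j-K-1}/D$ vertices have been raised to level $j$ by the first rule. The $j$th family has at most $t^2n_{j+1}$ paths, and at most $n_{j+1}$ paths have left it. So
$$n_j\le t^3n_{j+1}+2t^2n_{j-K-1}/D.$$
It follows that no $j\ge1$ maximizes $t^{4j}n_j$. Hence $n_j\le|V(G)|/t^{4j}$ at all times, and the process stops.
\end{proof}

\begin{lem}\label{l:cover}
Let $H\subseteq G$ have maximum degree at most $D$, and put $M_0=\lambda^4$. A \emph{cell} is a set of vertices at pairwise distance less than $\lambda^2$ in $H$. Then:
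\begin{enumerate}
\item[(i)] There is a multiset of cells such that each $v$ lies in between $M_0/2$ and $2M_0$ of them, and at most $2\eps M_0$ of these fail to contain $N_H[v]$.
\item[(ii)] There are $M_0$ sets, all of whose components are cells, such that each vertex lies in at least $(1-2\eps)M_0$ of them.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x_C$ be the probability that $C$ is a part in Theorem~\ref{t:pad}. For each $b\le M_0$, let each $C$ arrive according to an independent Poisson process of rate $x_C$. For (i), take all arrivals up to time one. For (ii), put $v$ in the $b$th set if the first arrival with index $b$ that contains $v$ also contains $N_H[v]$. Adjacent vertices of this set have the same first arrival, so its components are cells.

The requirements at $v$ fail with probability $\exp(-\Omega(\eps^2M_0))$. Each such event depends on at most $D^{\lambda^2+1}$ others. The Local Lemma applies.
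\end{proof}

Note that every cell has size at most $D^{\lambda^2+1}$, whose logarithm is polylogarithmic.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let all lists have size $k=(2+C\eps)t$, where $C$ is a large absolute constant. Take $f$ from Lemma~\ref{l:levels}, and put
$$W_j=\{v:j-\ell\le f(v)<j\},\qquad H_j=\{v:j-K\le f(v)<j\}.$$
Apply Lemma~\ref{l:cover}(i) to each $H_j$, and Lemma~\ref{l:cover}(ii) to each $W_j$. Call the components of the $b$th set for $W_j$ the \emph{$(j,b)$-pieces}.

By Lemma~\ref{l:levels}(ii), the neighbors above level $j$ of a $(j,b)$-piece can be made into a clique by contracting paths through level $j$. So the piece and this clique form a rooted graph. In particular, each of its vertices $v$ has $d_j(v)\le t$ neighbors above level $j$.

\smallskip\noindent\emph{Tags on vertices.}
A \emph{tag} is a pair $(j\bmod(\ell+1),b)$. There are $M=(\ell+1)M_0$ tags. Each vertex lies in pieces with at least $(1-3\eps)M$ different tags, and chooses one of these pieces uniformly at random. It takes the tag of that piece. Put $\gamma=1/((1-3\eps)M)$. By Theorem~\ref{t:medium}, Chernoff's inequality and the Local Lemma, we may assume the following.
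\begin{enumerate}
\item[(a)] The vertices choosing any given piece form a $\gamma$-colorable set in its rooted graph.
\item[(b)] If $v$ has $n\le t$ neighbors at some level between $f(v)$ and $f(v)+K$, then at most $\gamma n+t^{0.9}$ of them have any given tag.
\end{enumerate}
Indeed, each bad event has probability at most $\exp(-t^{1/3})$. By Lemma~\ref{l:levels}(i), the logarithm of the dependency degree is polylogarithmic.

\smallskip\noindent\emph{Tags on colors.}
Each uncolored vertex keeps the list of its colors not yet used on a neighbor. It may put a tag on some of them. Initially no color is tagged. We maintain that adjacent uncolored vertices never put different tags on the same color.

Put $\eta=\eps/(\ell M_0)$. For $j=\max f+K,\dots,1$, step $j$ has two parts.

First, \emph{refresh} each cell $P$ in the multiset for $H_j$, one after another. Select each color with probability $\eta$, and draw a uniformly random tag for each selected color. Let $v\in P$ be uncolored. If $N_{H_j}[v]\subseteq P$ and $f(v)<j-3\ell$, then $v$ puts the new tags on its selected colors, and we call the refresh \emph{productive} for $v$. Otherwise $v$ removes the tags from its selected colors. Uncolored vertices outside $H_j$ have no tagged colors, so the invariant is preserved. By Chernoff's inequality, we can fix an outcome in which, for every $v\in P$ and every tag, the number of colors at $v$ with that tag is within $t^{0.9}$ of its expectation.

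Second, for each $(j,b)$-piece in turn, color the vertices that chose it, using only colors that carry its tag. Every vertex is colored at some step. By (a), it suffices to show that a vertex $v$ with tag $\beta$, colored at step $j$, has at least $\gamma((2+\eps)t-d_j(v))$ colors tagged $\beta$ at that time.

\smallskip\noindent\emph{Counting the colors.}
Let $x$ be the current number of colors tagged $\beta$ at $v$. Let $U$ be the set of the $d_j(v)$ neighbors of $v$ above level $j$. Every neighbor with tag $\beta$ that is colored before the piece of $v$ belongs to $U$. By the invariant, coloring a neighbor reduces $x$ only if that neighbor has tag $\beta$, and then by at most one.

Neighbors outside $U$ are colored at steps at most $f(v)+2\ell$, hence after all productive refreshes. Let $T$ be $k$ minus the current number of colored vertices in $U$. A productive refresh replaces $x$ by at least $(1-\eta)x+\eta T/M-t^{0.9}$. Any other refresh of a cell containing $v$ replaces $x$ by at least $(1-\eta)x-t^{0.9}$.

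Give each moment the weight $\omega=(1-\eta)^r$, where $r$ is the number of refreshes containing $v$ between that moment and the coloring of $v$. Let $\omega(u)$ be the weight of the moment when $u$ is colored. Lemma~\ref{l:cover}(i) and the choice of $\eta$ and $K$ give three estimates:
\begin{itemize}
\item the initial moment has weight $O(\eps)$;
\item $\omega$ changes by $O(\eps)$ during any $\ell$ steps;
\item the sum of $\eta\omega$ over the unproductive refreshes containing $v$ is $O(\eps)$.
\end{itemize}
For the last, the final $3\ell$ steps contribute at most $6\eps$. In every earlier step, only an $O(\eps)$ fraction of these refreshes are unproductive.

The sum of $\eta\omega$ over all refreshes containing $v$ after the coloring of $u$ is $1-\omega(u)$. Also, no color is tagged at $v$ before step $f(v)+K$. Unrolling the recurrence therefore gives, when $v$ is colored,
$$x\ge\frac{k-O(\eps)t}{M}-\sum_{u\in U}\frac{1-\omega(u)}{M}-\sum_{u\in U_\beta}\omega(u),$$
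where $U_\beta$ is the set of vertices of $U$ with tag $\beta$ and level at most $f(v)+K$. The vertices of one level are colored within $\ell$ steps, so their values $\omega(u)$ differ by $O(\eps)$. By (b), the last sum is at most $\sum_{u\in U}\omega(u)/M+O(\eps)t/M$. Hence
$$x\ge\frac{k-d_j(v)-O(\eps)t}{M}\ge\gamma\big((2+\eps)t-d_j(v)\big)$$
for large $C$, as required. So $G$ is $(2+C\eps)t$-list-colorable. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
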